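\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\aut{\operatorname{Aut}}
\def\gal{\operatorname{Gal}}
\def\acl{\operatorname{acl}}
\def\tp{\operatorname{tp}}
\def\dcf{\operatorname{DCF}_0}
\def\vol{\operatorname{vol}}
\def\sch{\operatorname{Sch}}
\def\alg{\operatorname{alg}}
\def\U{\mathcal U}
\def\D{\mathcal D}
\def\W{\mathcal W}
\def\QQ{\mathbb Q}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\Gm{\mathbb G_{\operatorname m}}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\title[Trivial minimal types and Shimura varieties]{Trivial minimal types and Shimura varieties in differential-algebraic geometry}
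\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A structure theorem is proved for geometrically trivial minimal types of arbitrary order in differentially closed fields, over a base of finite transcendence degree over its constants. Up to interalgebraicity, either all dependence between solutions comes from birational symmetries of the equation, or the equation is a Hecke-invariant equation on a Shimura variety. It follows that
\begin{enumerate}
\item every such type is unimodular, and
\item in order three, unbounded multiplicities occur only for the Schwarzian equations of arithmetic Fuchsian groups.
\end{enumerate}
In order four and above the proof uses the recently announced abundance and abelianity theorems.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
The trichotomy of Hrushovski and Sokolovi\'c~\cite{HrSo} sorts the minimal types of differentially closed fields ($\dcf$) into those nonorthogonal to the constants, those nonorthogonal to a Manin kernel, and the geometrically trivial ones. The first two classes are governed by algebraic groups. Describing the third is a central problem of the subject. In this paper we bring the birational classification of algebraic varieties to bear on it.

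We give our main statements both for algebraic vector fields and for types. The dictionary is provided by Jaoui and Moosa~\cite{JM}. Consider the following condition on an irreducible algebraic vector field $(X,v)$ of positive dimension over an algebraically closed field of characteristic zero:
\begin{itemize}
\item[$(*)$] $(X^2,v^2)$ has no nontrivial rational first integral, and no generically finite cover of $(X,v)$ dominates a vector field of dimension strictly between $0$ and $\dim X$.
\end{itemize}
By Theorems~1.1 and~1.3 of~\cite{JM} and the trichotomy, $(*)$ says that the generic type of $(X,v)$ is minimal and trivial. All algebraic relations among generic solutions then come from {\em self-correspondences}, that is, irreducible invariant subvarieties of $X^2$ that are generically finite covers of both factors. The problem is to describe these.

In order one there are only finitely many self-correspondences, so the type is $\aleph_0$-categorical. This is due to Hrushovski, and to Freitag and Moosa~\cite{FM} over nonconstant parameters. Freitag and Scanlon~\cite{FS} showed that finiteness fails for the order three equation of the $j$-function, because of the Hecke correspondences. Casale, Freitag and Nagloo~\cite{CFN} treated other Fuchsian groups, and asked whether such failures always have an arithmetic source. For equations on higher-dimensional Shimura varieties see~\cite{BCFN,PS}. We prove, in every order and with no hypothesis on the form of the equation, that self-correspondences of unbounded degree always have such a source.

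By a {\em Shimura variety} we mean a quotient $S=\Gamma_S\backslash\D$ of a Hermitian symmetric domain of positive dimension by a torsion-free arithmetic lattice in $\aut(\D)$. If $h\in\aut(\D)$ commensurates $\Gamma_S$, the {\em Hecke correspondence} $T_h\subseteq S^2$ is the image of the graph of $h$. These varieties are defined over $\QQ^{\alg}$, see~\cite{Faltings}. We call a type $q=\tp(b/k)$ {\em automorphic} if $b$ is a Zariski generic point over $k$ of a Shimura variety and
\begin{enumerate}
\item for every commensurating $h\in\aut(\D)^\circ$, all points of $T_h(b)$ realise $q$, and
\item every realisation of $q$ in $\acl(kb)$ lies in $T_h(b)$ for some commensurating $h\in\aut(\D)$.
\end{enumerate}
A vector field is automorphic if its generic type is interdefinable with an automorphic type. Two vector fields are {\em isogenous} if they have a common generically finite cover.

\begin{theorem}
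\label{main}
If $(X,v)$ satisfies $(*)$ then exactly one of the following holds:
\begin{itemize}
\item[(a)] $(X,v)$ is isogenous to a vector field all of whose self-correspondences are graphs of birational automorphisms, or
\item[(b)] $(X,v)$ is isogenous to an automorphic vector field.
\end{itemize}
\end{theorem}

\begin{customthm}{\ref{main} (Model-theoretic formulation)}
Let $k$ be an algebraically closed differential field of finite transcendence degree over its constants, and let $p\in S(k)$ be minimal and geometrically trivial. Exactly one of the following holds:
\begin{itemize}
\item[(a)] $p$ is interalgebraic with a type any two dependent realisations of which are interdefinable over $k$, or
\item[(b)] $p$ is interalgebraic with an automorphic type.
\end{itemize}
Case~(b) occurs if and only if the multiplicities $[k\langle a,a'\rangle:k\langle a\rangle]$, for dependent realisations $a,a'$ of $p$, are unbounded.
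\end{customthm}

The second formulation is more general, as it includes nonautonomous equations, for instance over $\CC(t)^{\alg}$. In case~(a) the dependence classes of the new type are the orbits of a free action of the group of birational symmetries of the equation. We do not prove that this group is finite. So the classification of the trivial types that are not $\aleph_0$-categorical is not completed here: it is reduced to that question about birational symmetries.

The next result holds in both cases.

\begin{theorem}
\label{unimodular}
If $(X,v)$ satisfies $(*)$ then every self-correspondence has the same degree over both factors. In particular, every dominant rational self-map of $(X,v)$ is birational.
\end{theorem}

\begin{customthm}{\ref{unimodular} (Model-theoretic formulation)}
Every $p$ as in Theorem~\ref{main} is unimodular: $[k\langle a,a'\rangle:k\langle a\rangle]=[k\langle a,a'\rangle:k\langle a'\rangle]$ for all dependent realisations $a,a'$.
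\end{customthm}

In the order of the $j$-function we can name the equations in case~(b). Write $\sch$ for the Schwarzian derivative.

\begin{theorem}
\label{orderthree}
Suppose $p$ is in case~(b) of Theorem~\ref{main}, with Shimura variety~$S$. Then the order of $p$ is at least $\dim S+2$. If the order is three then $S$ is the quotient of the upper half-plane by an arithmetic Fuchsian group, and $p$ is interalgebraic with the generic type of
$$\sch(y)+R\cdot(\delta y)^2=c$$
on $S$, for some $c\in k$. Here $y\in\QQ^{\alg}(S)$ is nonconstant and $R$ is the Schwarzian of the uniformising coordinate with respect to $y$.
\end{theorem}

The precedent for Theorem~\ref{main} in algebraic geometry is S.~Mochizuki's~\cite{SMochizuki} use of Margulis' commensurator theorem to study {\em \'etale} correspondences of hyperbolic curves. In our situation the correspondences may be ramified, and nothing is assumed to be hyperbolic. Sections~\ref{sec:transverse} and~\ref{sec:etale} deal with ramification. We show that an equation of any order has only finitely many maximal families of movable poles, and deduce that the self-correspondences of a trivial type become simultaneously unramified over one open set of a suitable model. Section~\ref{sec:gt} then finds an equivariant quotient of general type, by showing that any other outcome would produce a definable group. Section~\ref{sec:shimura} maps this quotient to a Shimura variety. There we adapt to an incomplete metric the strategy of Nadel~\cite{Nadel}, Frankel~\cite{Frankel}, and Farb and Weinberger~\cite{FW}. The three theorems are deduced in Section~\ref{sec:dcf}.

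In order at least four our proofs depend on the 2026 preprints~\cite{abundance,minmod,abelianity}, through Facts~\ref{gmm} and~\ref{abelian} only. In order at most three they do not.

\medskip
\subsection{Notation}
We work in a saturated model $(\U,\delta)$ of $\dcf$. The differential field generated by $a$ over $k$ is $k\langle a\rangle$, and its transcendence degree over $k$ is the {\em order} of $\tp(a/k)$. Birational properties of a function field or of an open variety, such as the Kodaira dimension $\kappa$, are those of a smooth projective model.

\bigskip
\section{Preliminaries on self-correspondences}
\label{sec:prelims}

\noindent
Fix $k$ and $p$ as in Theorem~\ref{main}. Triviality is used in the following standard form, see~\cite[\S2.5]{GST}.

\begin{fact}
\label{trivial}
Suppose $q\in S(k)$ is minimal and trivial, and $B$ is any set. Realisations of $q$ that are pairwise independent over $k$, and that lie outside $\acl(kB)$, are independent over $kB$.
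\end{fact}

Hence dependence and multiplicities are unchanged by nonforking extension, and it suffices to prove the theorems over the algebraic closure of the canonical base of $p$. This field has finite transcendence degree over $\QQ$, since every element of $k$ satisfies a differential equation with constant coefficients. So we assume from now on that $k$ has finite transcendence degree over $\QQ$. We fix an embedding of fields $k\subseteq\CC$, by which we view varieties over $k$ as complex varieties.

Let $a\models p$, let $n$ be the order of $p$, and set
$$K:=k\langle a\rangle,\qquad \Omega:=K^{\alg},\qquad U:=\gal(\Omega/K).$$
As $p$ is orthogonal to the constants, $\Omega$ has the same field of constants $C$ as $k$.

Let $G$ be the group of differential automorphisms of $\Omega$ over $k$, with the topology of pointwise convergence. It is locally compact, with $U$ a compact open subgroup. For every compact open $V\leq G$, the fixed field $\Omega^V$ is finitely generated over $k$ and $\Omega/\Omega^V$ is Galois with group $V$. The realisations of $p$ that depend on $a$ are the $ga$ with $g\in G$, and
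\begin{equation}
\label{index}
[k\langle a,ga\rangle:k\langle a\rangle]=[U:U\cap gUg^{-1}].
\end{equation}

\begin{definition}
We call $p$ {\em discrete} if $G$ has a compact open normal subgroup.
\end{definition}

\begin{lemma}
\label{stabiliser}
\begin{itemize}
\item[(i)] The pointwise stabiliser of a $G$-stable subset of $\Omega$ that is not contained in $k$ is compact and normal.
\item[(ii)] $p$ is discrete if and only if case~(a) of Theorem~\ref{main} holds. The multiplicities~\eqref{index} are then bounded.
\end{itemize}
\end{lemma}

\begin{proof}
If $c\in\Omega\setminus k$ then $\Omega$ is algebraic over $k\langle c\rangle$, by minimality. So the stabiliser of $c$ is the compact group $\gal(\Omega/k\langle c\rangle)$. This gives~(i).

A compact open subgroup $V$ is normal if and only if $\Omega^V$ is $G$-stable. Writing $\Omega^V=k\langle b\rangle$, this says that every realisation of $\tp(b/k)$ dependent on $b$ is interdefinable with $b$. Boundedness of the indices $[V:V\cap gVg^{-1}]$ does not depend on $V$, because all compact open subgroups are commensurable. This gives~(ii).
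\end{proof}

The next lemma will rule out quotients of abelian or multiplicative type.

\begin{lemma}
\label{finiterank}
Let $A$ be $\Gm$ or an abelian variety over $k$. Suppose that the $G$-orbit of some $b\in A(\Omega)\setminus A(k)$ generates a subgroup of finite rank in $A(\Omega)/A(k)$. Then $p$ is discrete.
\end{lemma}

\begin{proof}
There is a $k$-definable homomorphism $\mu:A(\U)\to\U^r$ with finite-dimensional kernel, namely the logarithmic derivative or the Manin homomorphism~\cite{Marker}. By hypothesis, the $k$-span of $1$ and of the coordinates of all $\mu(gb)$ is finite-dimensional. It is $G$-stable, and an open subgroup fixes it pointwise. By Lemma~\ref{stabiliser}(i) it suffices to show that $\mu(b)\notin k^r$.

Suppose $\mu(b)\in k^r$. The type of $b$ over $k$ is interalgebraic with $p$, so it is minimal and trivial. Take independent realisations $b_1,\dots,b_m$ of it, and let $s$ be their sum. Each $b_i$ is definable from $s$ and the others, so Fact~\ref{trivial} forces all $b_i$ into $\acl(ks)$. Hence $s$ has order at least $m$ over $k$. But $\mu(s)\in k^r$, so this order is at most $\dim\ker\mu$. This is absurd for large $m$.
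\end{proof}

\medskip
\subsection{Two facts from birational geometry}

\begin{fact}[\cite{abundance,minmod}]
\label{gmm}
A projective log canonical pair $(B,\Delta)$ over an algebraically closed field of characteristic zero, with rational boundary and with $K_B+\Delta$ pseudo-effective, has a minimal model on which the log canonical divisor is semiample.
\end{fact}

In particular log canonical rings are finitely generated. Also, by~\cite{BDPP}, a variety that is not uniruled has $\kappa\geq0$.

\begin{fact}[\cite{abelianity}]
\label{abelian}
A smooth complex projective variety with $\kappa=0$ has virtually abelian fundamental group.
\end{fact}

We use these only in dimension at most $n$. In dimension at most three they were known earlier, see~\cite{KMM,CC}.

\bigskip
\section{Transverse divisors}
\label{sec:transverse}

\noindent
In this section $F$ is any finitely generated extension of $C$, of transcendence degree $r+1$, with a nonzero $C$-linear derivation $\delta$. For a divisorial valuation $w$ of $F/C$, put
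$$\ell(w):=\min\{w(\delta x/x):x\in F^\times\}.$$
The minimum exists because some nonzero multiple of $\delta$ preserves the valuation ring $\mathcal O_w$.

\begin{definition}
We call $w$ {\em transverse} if $w(\delta u)>\ell(w)$ for all units $u$ of $\mathcal O_w$.
\end{definition}

For example, on a smooth model where $\delta$ is regular, every prime divisor that is not invariant is transverse. Informally, a transverse valuation is a family of Puiseux series solutions with the largest possible number of parameters.

Choose $h\in F$ with $w(h)=\ell(w)$, and set $\partial=\delta/h$. Then $\partial$ is logarithmic, meaning that $\partial x/x\in\mathcal O_w$ for all $x\neq0$. Transversality says that $\partial$ induces the zero derivation on the residue field. In characteristic zero a logarithmic derivation remains logarithmic on finite extensions. So neither $\ell(w)$ nor transversality changes when $w$ is extended to an algebraic extension of $F$. If $w$ is transverse then the residue of $\partial x/x$ is a nonzero homomorphism in $x$ that kills units. Therefore
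\begin{equation}
\label{hopital}
w(\delta x)=w(x)+\ell(w)\qquad\text{whenever }x\neq0\text{ and }w(x)\neq0.
\end{equation}

\begin{theorem}
\label{finitetransverse}
For each $f\in F^\times$, the set $\W$ of transverse valuations $w$ with $w(f)>0$ is finite.
\end{theorem}

The content is that only finitely many exceptional divisors over a given model are transverse. For surfaces this is a classical consequence of reduction of singularities. We give a direct proof in all dimensions.

Assume $\W\neq\emptyset$, and set $\partial:=(f/\delta f)\delta$. Normalise each $w\in\W$ by $w(f)=1$. Then $\partial x/x$ has residue $w(x)$ for all $x\neq0$. Let $\frac1e\ZZ$ be the value group of $w$, and adjoin $f^{1/e}$ to the completion of $F$. If $\mathfrak m$ is the maximal ideal of the resulting valuation ring, then $\partial$ acts on $\mathfrak m^j/\mathfrak m^{j+1}$ as multiplication by $j/e$. So the constants of $\partial$ form a coefficient field $\mathfrak k=\mathfrak k_w$, and
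$$F\subseteq\mathfrak k((f^{1/e})),\qquad \partial=f\frac{d}{df}.$$
The field $\mathfrak k$ has transcendence degree $r$ over $C$. Let $D_1,\dots,D_r$ be a basis of its $C$-derivations, acting coefficientwise on series. They commute with $\partial$. Evaluating on $f$ and on $r$ elements with algebraically independent residues shows that $D_1,\dots,D_r,\partial$ restrict to a basis of the $C$-derivations from $F$ to $\mathfrak k((f^{1/e}))$.

\begin{lemma}
\label{sard}
For $\varphi\in F$, only finitely many $c\in C$ satisfy $w(\varphi-c)>0$ for some $w\in\W$. In particular, for $x\in F^\times$ the set $\{w(x):w\in\W\}$ is finite.
\end{lemma}

\begin{proof}
We may assume $\varphi\notin C$. Let $s\geq1$ be least such that $\partial^s\varphi$ is algebraic over $C(\varphi,\dots,\partial^{s-1}\varphi)$. Then there is a relation among K\"ahler differentials
\begin{equation}
\label{linearised}
d(\partial^s\varphi)+\sum_{j<s}a_j\,d(\partial^j\varphi)=0,\qquad a_j\in F,
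\end{equation}
and the $d(\partial^j\varphi)$ with $j<s$ are linearly independent.

Suppose $w(\varphi-c)>0$. The series $D_1\varphi,\dots,D_r\varphi,\partial\varphi$ have positive order, and by~\eqref{linearised} they solve $\partial^sy+\sum a_j\partial^jy=0$. The matrix of their derivatives of order less than $s$ has rank $s$, so they span an $s$-dimensional $\mathfrak k$-space of solutions. Choose a basis $y_1,\dots,y_s$ with distinct orders $\alpha_1,\dots,\alpha_s>0$. The linear system
$$\sum_{j<s}a_j\frac{\partial^jy_i}{y_i}=-\frac{\partial^sy_i}{y_i}\qquad(1\leq i\leq s)$$
reduces to a Vandermonde system. So all $a_j$ lie in $\mathcal O_w$, and $a_0$ has residue $\pm\prod\alpha_i\neq0$.

Take a smooth projective model of $F$ on which the $a_j$ and $\varphi,\dots,\partial^s\varphi$ define morphisms to $\mathbb P^1$. Let $Z$ be the locally closed set where they are all finite, $a_0\neq0$, and $\partial\varphi=\dots=\partial^s\varphi=0$. This set does not depend on $w$. By~\eqref{linearised}, $d\varphi$ vanishes on the smooth locus of $Z$, so $\varphi(Z)$ is finite. We have shown that the generic point of the centre of $w$ lies in $Z$, so $c\in\varphi(Z)$.

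For the last assertion take $\varphi=\partial x/x$.
\end{proof}

For $x\in F^\times$ and $w\in\W$ write $x=\sum_{m\geq1}c_mf^{\beta_m}$, with $c_m\in\mathfrak k^\times$ and $\beta_1<\beta_2<\cdots$. Call $m$ a {\em jump} if $\beta_m$ is not in the group $A_m$ generated by $1,\beta_1,\dots,\beta_{m-1}$. The following is a Newton polygon argument of the kind found in~\cite{GS,Cano}; compare~\cite{Fortuny} for planar vector fields.

\begin{lemma}
\label{jumps}
The number of jumps of $x$ is bounded independently of $w$.
\end{lemma}

\begin{proof}
Fix a nonzero $P\in C[f][Y_0,\dots,Y_r]$ vanishing at
$$(x,\partial x,\dots,\partial^rx)=\sum_mf^{\beta_m}y_m,\qquad y_m:=c_m(1,\beta_m,\dots,\beta_m^r).$$
Let $\mathbf x_m$ be the sum of the first $m-1$ terms on the right. Let $P_m\in\mathfrak k[Y]$ be the coefficient of the lowest power of $f$ in $P(\mathbf x_m+f^{\beta_m}Y)$. Then $P_m(y_m)=0$. Let $\mu\geq1$ be the multiplicity of $P_m$ at $y_m$, and let $T$ be the degree $\mu$ part of $P_m(y_m+Y)$.

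To pass from $m$ to $m+1$ we substitute $y_m+f^{\epsilon}Y$ for $Y$, where $\epsilon=\beta_{m+1}-\beta_m>0$. The terms of degree greater than $\mu$ then have higher order in $f$ than $T$ has. So $\deg P_{m+1}\leq\mu\leq\deg P_m$. If $\deg P_{m+1}=\deg P_m$ then $P_m=T(Y-y_m)$, and $T$ is the top degree part of both $P_m$ and $P_{m+1}$.

Suppose in addition that $m$ is a jump. The terms of degree $j$ in $P(\mathbf x_m+f^{\beta_m}Y)$ involve only exponents in $j\beta_m+A_m$. So $P_m$ has no terms of degree $\mu-1$. That is, the derivative of $T$ in the direction $(1,\beta_m,\dots,\beta_m^r)$ vanishes. The directions that kill $T$ form a proper subspace of $\mathfrak k^{r+1}$, which contains at most $r$ vectors of this shape. Thus each interval of indices on which $\deg P_m$ is constant contains at most $r+1$ jumps, and there are at most $(r+1)\deg_YP$ jumps in all.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finitetransverse}]
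Complete $f$ to a transcendence basis $f,x_1,\dots,x_r$ of $F/C$. By Lemma~\ref{sard}, after multiplying by powers of $f$, we may assume $w(x_l)\geq0$ for all $l$ and all $w\in\W$. For each $w$ the series $J:=\det(D_ix_l)$ is nonzero. Write $d(\partial x_l)=\sum_m b_{lm}dx_m+b_l\,df$. Then $\partial J/J=\sum_lb_{ll}$ is an element of $F$ that does not depend on $w$. Its residue is the order of $J$, so by Lemma~\ref{sard} this order has a bound $\alpha$ independent of $w$. Hence $J$ stays nonzero if we discard from each $x_l$ the terms of exponent greater than $\alpha$. It follows that the coefficients of the terms of exponent at most $\alpha$ generate a field of transcendence degree $r$ over $C$.

The $m$th exponent of $x_l$ is the value of $w$ on
\begin{equation}
\label{kill}
(\partial-\beta_1)\cdots(\partial-\beta_{m-1})x_l\in F,
\end{equation}
where $\beta_1,\dots,\beta_{m-1}$ are the earlier exponents. We set it equal to $\infty$ if the series has terminated. By Lemma~\ref{sard} and induction on $m$, it takes finitely many values on $\W$.

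Suppose $\W$ is infinite. A diagonal argument gives a sequence of distinct valuations in $\W$ along which each exponent of each $x_l$ is eventually constant. By Lemma~\ref{jumps} the limiting sequences of exponents have finitely many jumps. So they have a common denominator $e$, and only finitely many of their terms are at most $\alpha$. Thus infinitely many $w$ give the same exponents up to $\alpha$.

For these $w$, the $e$th powers of the corresponding coefficients are, up to nonzero rational factors, the residues of fixed elements of $F$, namely $f^{-e\beta_m}$ times the $e$th power of~\eqref{kill}. So there are $u_1,\dots,u_r\in F$ whose residues are algebraically independent for infinitely many $w\in\W$. All these $w$ extend the $f$-adic valuation of $C(u_1,\dots,u_r)(f)$. That valuation has only finitely many extensions to the finite extension $F$, a contradiction.
\end{proof}

\bigskip
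\section{Removing ramification}
\label{sec:etale}

\noindent
We return to the setting of Section~\ref{sec:prelims}. Say that a Galois extension of a function field over $k$ has {\em finite ramification} if it is ramified along only finitely many prime divisors of a model. By purity of the branch locus, it is then a union of finite \'etale covers of one smooth variety. In particular its Galois group is topologically finitely generated.

\begin{theorem}
\label{etale}
There are a compact normal subgroup $N\leq G$ and a compact open subgroup $U^+\geq N$ such that $\Omega^N/\Omega^{U^+}$ has finite ramification.
\end{theorem}

By a {\em divisor} of $\Omega$ we mean a valuation, up to equivalence, that is trivial on $k$ and whose residue field has transcendence degree $n-1$ over $k$. Choose a differential subfield $F\subseteq K$, finitely generated as a field over $C$, with $kF=K$ and containing a transcendence basis of $k/C$. Then $\Omega=F^{\alg}$, and a divisor of $\Omega$ restricts to a divisorial valuation of $F/C$. So we may speak of transverse divisors, and $G$ permutes them.

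The $U$-orbits of divisors are the divisorial valuations of $K/k$. Restriction from these to $F$ is finite-to-one, since a prime divisor has finitely many geometric components. For a divisor $w$, let $I_w\leq G$ be the closed subgroup of elements that fix $w$ and act trivially on its residue field.

Fix a finitely generated $\delta$-stable $k$-algebra $R$ with fraction field $K$, containing an element $x$ with $\delta x\in R^\times$. Let $W$ be the set of transverse divisors $w$ with $R\not\subseteq\mathcal O_w$. By Theorem~\ref{finitetransverse}, applied to the inverses of generators of $R$, the set $W$ is a finite union of $U$-orbits.

\begin{lemma}
\label{inertia}
If $w$ is transverse and $w\notin W$ then $I_w\leq U$.
\end{lemma}

\begin{proof}
We have $w(x)\geq0$ and $w(\delta x)=0$. So $\ell(w)<0$, by transversality if $x$ is a unit and by~\eqref{hopital} if not. Let $g\in I_w$ and $y\in R$, and put $z:=gy-y$. For all $j$ the element $\delta^jz=g(\delta^jy)-\delta^jy$ has positive valuation. If $z\neq0$ then~\eqref{hopital} gives $w(\delta^jz)=w(z)+j\ell(w)$ for all $j$, which is eventually negative. So $g$ fixes $R$.
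\end{proof}

Let $W_0$ consist of those $w\in W$ whose $G$-orbit is a finite union of $U$-orbits, and let $W_1:=W\setminus W_0$. The next proof is a topological form of Neumann's separation lemma.

\begin{lemma}
\label{separation}
For any $w_1,\dots,w_m\in W_1$, the groups $I_{w_1},\dots,I_{w_m}$ lie in a single conjugate of $U$.
\end{lemma}

\begin{proof}
Topologise $G\cdot W_1$ as a disjoint union of coset spaces of $G$. It is locally compact and Hausdorff, and its $U$-orbits are compact and open. So $W_1$ is compact, while no $G$-orbit is relatively compact. In the one-point compactification $\mathcal X$, every orbit closure therefore contains the fixed point $\infty$.

By compactness, the orbit closure of $(w_1,\dots,w_m)$ in $\mathcal X^m$ contains a point whose first coordinate is $\infty$. The orbit closure of that point contains one whose first two coordinates are $\infty$, and so on. Thus $(\infty,\dots,\infty)$ is in the orbit closure of $(w_1,\dots,w_m)$. Hence some $g\in G$ has $gw_i\notin W_1$ for all $i$. Clearly $gw_i\notin W_0$. By Lemma~\ref{inertia}, $I_{w_i}\leq g^{-1}Ug$ for all $i$.
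\end{proof}

\begin{proof}[Proof of Theorem~\ref{etale}]
Let $\Sigma$ be the union of $\{1\}$ and the $I_w$ with $w\in W_1$. Each of these groups is compact by Lemma~\ref{separation}, and $W_1$ is a finite union of $U$-orbits. So $\Sigma$ is compact and invariant under conjugation by $U$. Choose a finite $\Phi\subseteq\Sigma$ with $\Sigma U=\Phi U$. Then $U\Phi\subseteq U\Sigma=\Phi U$, so
$$U^+:=\langle U,\Sigma\rangle=\langle\Phi\rangle U.$$
By Lemma~\ref{separation}, $\langle\Phi\rangle$ is relatively compact. Hence the open subgroup $U^+$ is compact.

Let $N$ be the closed subgroup generated by the $I_w$ with $w$ transverse and outside $G\cdot W_0$. It is normal in $G$. Each such $w$ is in $W_1$ or outside $W$, so $N\leq U^+$.

Take a smooth affine model of $\Omega^{U^+}$ with $\delta$-stable coordinate ring. By the definition of $N$, a prime divisor of this model that ramifies in $\Omega^N$ either lies below $G\cdot W_0$ or is not transverse. There are finitely many of the first kind. Those of the second kind are invariant under $\delta$. If there were infinitely many, the Jouanolou--Hrushovski theorem (see~\cite{FM}), applied after spreading the model out over $C$, would give a constant of $\Omega$ outside $C$. There is no such constant.
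\end{proof}

\bigskip
\section{Reduction to general type}
\label{sec:gt}

\noindent
In this section and the next we assume that $p$ is not discrete.

Among the $G$-stable fields $M$ with $k\subsetneq M\subseteq\Omega^N$, choose one of least transcendence degree $d$ over $k$. It need not be a differential field. By Lemma~\ref{stabiliser}(i) the action of $G$ on $M$ has compact kernel. Let $\overline G$ be the quotient by this kernel. As $p$ is not discrete, $\overline G$ is not compact and its compact open subgroups are infinite. By a {\em level} we mean a field $M^V$ with $V\leq\overline G$ compact and open. The levels are function fields over $k$, they form a directed system with union $M$, and $\overline G$ permutes them.

The field $M$ has finite ramification over every level. It suffices to check this for the level $M\cap\Omega^{U^+}$. Choose a smooth surjective morphism $X\to B$ from a model of $\Omega^{U^+}$ to a model of this level, with $B$ smooth and $\Omega^N$ unramified over $X$. Any prime divisor of $B$ lifts with ramification index one to $X$, hence to $\Omega^N$, hence to $M$.

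\begin{theorem}
\label{generaltype}
All sufficiently large levels are of general type.
\end{theorem}

To each level attach the function field of the base of its maximal rationally connected fibration. These subfields increase with the level, so their union is $G$-stable. By the choice of $M$ it is $k$ or has transcendence degree $d$. So either all levels are rationally connected, or all large levels are not uniruled and have $\kappa\geq0$ by Fact~\ref{gmm}. In the second case, argue in the same way with the subfields generated by ratios of regular pluricanonical forms of equal weight. We find that large levels all have $\kappa=0$ or all have $\kappa=d$. Theorem~\ref{generaltype} thus follows from the next two lemmas.

\begin{lemma}
Not all levels are rationally connected.
\end{lemma}

\begin{proof}
Suppose they are. By~\cite{PrSh,Birkar} there is a constant $J_d$ such that every finite group of birational automorphisms of a rationally connected $d$-fold has an abelian subgroup of index at most $J_d$. This applies to all finite continuous quotients of a compact open $V\leq\overline G$. Since $V$ is topologically finitely generated, it has finitely many open subgroups of index at most $J_d$, and their intersection is abelian. So we may take $V$ abelian.

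The Picard group of a smooth projective rationally connected variety is finitely generated. Hence $M^V$ has a smooth affine model $B$, with trivial Picard group, over which $M$ is unramified. We write the torsion-free group $M^\times/k^\times$ additively. Let $\Theta_0:=\mathcal O(B)^\times/k^\times$, which is finitely generated, and let $\Theta_1$ be the group of elements of $M^\times/k^\times$ that have a positive multiple in $\Theta_0$. By Kummer theory $\Theta_1/\Theta_0$ is the character group of $V$, so it is infinite.

For a subgroup $\Theta\leq M^\times/k^\times$ of finite rank, let $\Theta^\flat$ be the identity component of the closure of $\Theta$ in $\Theta\otimes\RR$. It is a subspace of $(M^\times/k^\times)\otimes\RR$, and it is unchanged if we add a finitely generated group to $\Theta$. The closure of $\Theta_1/\Theta_0$ in the compact torus $(\Theta_0\otimes\RR)/\Theta_0$ has positive dimension. So $\Theta_1^\flat$ is a nonzero rational subspace of $\Theta_0\otimes\RR$.

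We claim that $\Theta^\flat\subseteq\Theta_1^\flat$ for every $\Theta$ of finite rank. Choose a level $E\supseteq M^V$ such that each element of $\Theta$ has a positive multiple in $E^\times/k^\times$. Each element of $\Theta$ then defines a character of $\gal(M/E)$, and this character extends to $V$. Therefore $\Theta\subseteq\Theta_1+\Theta'$, where
$$\Theta':=(\Theta+\Theta_1)\cap(E^\times/k^\times).$$
Now $\Theta'$ has finite rank and $E^\times/k^\times$ is free abelian, so $\Theta'$ is finitely generated. The claim follows.

Applying the claim to the groups $g\Theta_1$ shows that $\Theta_1^\flat$ is $G$-stable. So a nonzero element of $\Theta_0\cap\Theta_1^\flat$ has a $G$-orbit of finite rank. By Lemma~\ref{finiterank}, $p$ is discrete, a contradiction.
\end{proof}

\begin{lemma}
It is impossible that all large levels have $\kappa=0$.
\end{lemma}

\begin{proof}
Suppose they do. By Fact~\ref{gmm}, a large level has a $\QQ$-factorial terminal projective model $B$ with $K_B\sim_\QQ0$. Let $Z$ be the sum of the prime divisors of $B$ that ramify in $M$. Let $\widetilde B\to B$ be a smooth projective model of a larger level, Galois over $k(B)$ and ramified along every component of $Z$.

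The pullback of a nowhere vanishing pluricanonical form on $B$ is regular on $\widetilde B$. It vanishes along every prime divisor that maps into $Z$. Indeed, such a divisor either is ramified over a component of $Z$, or lies over an exceptional valuation of $B$, which has positive discrepancy. Hence $\kappa(B,Z)\leq\kappa(\widetilde B)=0$.

Apply Fact~\ref{gmm} to the klt pair $(B,\epsilon Z)$, with $\epsilon>0$ small and rational. We obtain a birational contraction to a klt variety $B'$ on which the transform of $Z$ is semiample of Iitaka dimension zero, hence is zero. So $M$ is unramified in codimension one over $B'$. By~\cite[Theorem~1.1]{GKP}, in a tower of Galois covers of a klt variety that are \'etale in codimension one, all but finitely many steps are \'etale. So $M$ is a union of \'etale covers of a projective model of some level $M^V$, and hence also of a resolution of that model.

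By Fact~\ref{abelian} the infinite group $V$ is virtually abelian. So some larger level has a smooth projective model with infinite first homology, and thus a nonzero Albanese variety $A$. Every large level $E$ has irregularity at most $d$, because $\kappa(E)=0$, see~\cite{Kawamata}. So the rank of $A(E)/A(k)=\operatorname{Hom}(\operatorname{Alb}(E),A)$ is at most $4d^2$. The $G$-stable group $A(M)/A(k)$ is therefore nonzero and of finite rank. By Lemma~\ref{finiterank}, $p$ is discrete, a contradiction.
\end{proof}

\bigskip
\section{The Shimura quotient}
\label{sec:shimura}

\noindent
Our goal in this section is the following.

\begin{theorem}
\label{shimura}
Suppose $p$ is not discrete. Then $G$ is unimodular. Moreover, there are a Shimura variety $S=\Gamma_S\backslash\D$, a point $b\in S(\Omega)$ generic over $k$, and a subgroup $\Lambda_S$ of the commensurator of $\Gamma_S$, such that:
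\begin{itemize}
\item[(i)] $\Lambda_S\cap\aut(\D)^\circ$ is dense in $\aut(\D)^\circ$,
\item[(ii)] for each $g\in G$ there is $h\in\Lambda_S$ with $(b,gb)\in T_h$, and
\item[(iii)] for each $h\in\Lambda_S$ there is $g\in G$ with $(b,gb)\in T_h$.
\end{itemize}
\end{theorem}

\medskip
\subsection{An invariant metric}
Divisors of $M$ are defined as for $\Omega$. Call one {\em cuspidal} if its inertia group in some, equivalently every, compact open subgroup of $\overline G$ is infinite. This notion is $\overline G$-invariant. Call a compact open $V$ {\em small} if $M^V$ is of general type and every divisor that is not cuspidal has trivial inertia in $V$. Conjugates and open subgroups of small subgroups are small.

\begin{proposition}
\label{tower}
Small subgroups exist. To each small $V$ one can attach a smooth quasi-projective model $Y(V)$ of $M^V$, with a K\"ahler metric of finite volume, in such a way that inclusions $V'\leq V$ induce finite \'etale local isometries $Y(V')\to Y(V)$, and each $g\in\overline G$ induces an isometric isomorphism $Y(V)\to Y(gVg^{-1})$.
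\end{proposition}

\begin{proof}
Take $V$ with $M^V$ of general type. Take a smooth projective model $B$ and a simple normal crossings divisor $\sum D_i$ outside of which $M$ is unramified. At each stratum, lying on the $D_i$ with $i\in I$, local monodromy gives a homomorphism $\ZZ^I\to V$. By Abhyankar's lemma, the inertia group of a divisor $w$ centred on this stratum is, up to conjugacy, topologically generated by the image of the vector $(\operatorname{ord}_wD_i)_{i\in I}$. The images of these finitely many homomorphisms contain finitely many nontrivial torsion elements. An open normal subgroup that avoids them is small.

Now let $V$ be small, with $B$ and the $D_i$ chosen as above. Blowing up strata subdivides the cones $\QQ_{\geq0}^I$, and we can thereby give any finite set of rational linear forms a constant sign on each cone. So we may assume that, at each stratum, the vectors of $\QQ_{\geq0}^I$ with a positive multiple in the kernel of local monodromy form a face. Let $\Delta$ be the sum of the cuspidal $D_i$. The description of inertia now shows that a divisor is cuspidal if and only if its centre lies in $\Delta$.

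It follows that $\bigoplus_mH^0(B,m(K_B+\Delta))$ is intrinsic. It is the ring of pluricanonical forms of $M^V$ with at most logarithmic poles along the cuspidal divisors and no poles along the others. By Fact~\ref{gmm} it is finitely generated. Its Proj is the log canonical model $(B_V,\Delta_V)$, where $\Delta_V$ is the sum of the cuspidal prime divisors of $B_V$. Define $Y(V)$ to be the smooth locus of $B_V\setminus\Delta_V$. By purity, $M$ is a union of \'etale covers of $Y(V)$. Elements of $\overline G$ induce isomorphisms of these models.

Let $V'$ be open and normal in $V$. Only cuspidal divisors ramify in $M^{V'}/M^V$, so the ring attached to $V$ is the ring of $V/V'$-invariants in that attached to $V'$. Hence $\pi:B_{V'}\to B_V$ is the quotient by $V/V'$, and $K_{B_{V'}}+\Delta_{V'}=\pi^*(K_{B_V}+\Delta_V)$. Clearly $\pi^{-1}Y(V)\subseteq Y(V')$.

For the reverse inclusion it suffices to show that $V/V'$ acts freely on $Y(V')$. Suppose an element $\sigma$ of prime order fixes $y\in Y(V')$. Choose local coordinates at $y$ on which $\sigma$ acts by $\zeta^{a_i}$, with $\zeta$ a root of unity and $a_i\geq1$. Then $\sigma$ lies in the inertia group of the monomial valuation with weights $a_i$. As $V$ is small, this valuation is cuspidal. That is impossible for a valuation centred on $Y(V')$. So $Y(V')\to Y(V)$ is finite \'etale. For arbitrary $V'\leq V$, pass to a smaller normal subgroup.

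Finally, we apply~\cite[Theorem~C]{BG} to a log resolution of $(B_V,\Delta_V)$. It gives a unique current $\omega\in c_1(K_{B_V}+\Delta_V)$ that solves $\operatorname{Ric}\omega=-\omega+[\Delta_V]$ and restricts to a smooth K\"ahler metric on $Y(V)$ with $\int\omega^d=(K_{B_V}+\Delta_V)^d$. By uniqueness these metrics are compatible with the maps $\pi$ and with $\overline G$.
\end{proof}

Fix a small $V$ and put $Y:=Y(V)$. For $g\in\overline G$, the variety $Y(V\cap gVg^{-1})$ covers both $Y$ and $Y(gVg^{-1})$, which have the same volume. So the two degrees agree. Thus $\overline G$ is unimodular, and so is $G$, the kernel being compact.

The group $\overline G$ acts on $\varprojlim Y(V')(\CC)$, which is a principal $V$-bundle over $Y(\CC)$. Let $\widetilde Y$ be a path component, viewed as a connected covering manifold of $Y(\CC)$. Let $\Lambda\leq\overline G$ be its stabiliser, and let $\Gamma:=\Lambda\cap V$. Then $\Gamma$ is the deck group of $\widetilde Y\to Y$. As $V$ permutes the path components transitively, $\overline G=\Lambda V$. So $\Gamma$ has infinite index in $\Lambda$.

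The group $\Lambda$ acts faithfully on $\widetilde Y$ by holomorphic isometries, and it commensurates $\Gamma$. For $\Gamma'$ of finite index in $\Gamma$, the quotient $\Gamma'\backslash\widetilde Y$ is a finite \'etale cover of $Y$, so is an algebraic variety of general type. The isomorphisms between such quotients induced by elements of $\Lambda$ are algebraic, by construction.

\medskip
\subsection{A semisimple Lie group}
The isometries of a connected Riemannian manifold, complete or not, form a Lie group that acts properly. Let $\overline\Lambda$ be the closure of $\Lambda$ in the isometry group of $\widetilde Y$, and let $H$ be its identity component. These groups act holomorphically, and $\Lambda\cap H$ is dense in $H$.

\begin{lemma}
$H$ is nontrivial and $\Gamma\cap H$ is a lattice in $H$.
\end{lemma}

\begin{proof}
Let $\nu$ be a left Haar measure on $\overline\Lambda$, and let $O\subseteq\widetilde Y$ be nonempty, open and relatively compact. The function $y\mapsto\nu\{g:y\in gO\}$ is $\overline\Lambda$-invariant, and it is bounded by properness. Its integral over $Y$ is therefore finite. By unfolding, this integral is $\nu(\mathcal F)\vol(O)$, where $\mathcal F$ is a fundamental domain for $\Gamma\backslash\overline\Lambda$. So $\Gamma$ is a lattice in $\overline\Lambda$. As it has infinite index, $\overline\Lambda$ is not discrete. As $H$ is open, $\Gamma\cap H$ is a lattice in $H$.
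\end{proof}

We use the following properties of a variety $B$ of general type and dimension $d$.

\begin{fact}
\label{gtfacts}
\begin{itemize}
\item[(a)] The group of birational automorphisms of $B$ has order at most $c_d\vol(K_B)$, where $c_d$ depends only on $d$, see~\cite{HMX}.
\item[(b)] A holomorphic map of generic rank $d$ from a smooth quasi-projective variety to $B$ is rational, and a given variety admits only finitely many dominant rational maps to $B$, see~\cite{KO}.
\end{itemize}
\end{fact}

\begin{lemma}
\label{noabelian}
There is no nontrivial closed connected abelian subgroup $Z\leq H$ that is normalised by $\Gamma$ and has $Z/(\Gamma\cap Z)$ compact.
\end{lemma}

\begin{proof}
Given such a $Z$, let $Z_m$ be the preimage of the $m$-torsion of $Z/(\Gamma\cap Z)$. Then $\Gamma$ has index $m^{\dim Z}$ in the group $\Gamma Z_m$. Let $\Gamma'\leq\Gamma$ be normal and of finite index in $\Gamma Z_m$. The group $\Gamma Z_m/\Gamma'$ acts faithfully on $\Gamma'\backslash\widetilde Y$, and it acts birationally by Fact~\ref{gtfacts}(b).

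Fix a normal crossings compactification $(B,D)$ of $Y$. The canonical volume of the \'etale cover $\Gamma'\backslash\widetilde Y$ is at most $[\Gamma:\Gamma']\vol(K_B+D)$. So Fact~\ref{gtfacts}(a) gives $m^{\dim Z}\leq c_d\vol(K_B+D)$ for all $m$, which is absurd.
\end{proof}

\begin{proposition}
$H$ is semisimple and not compact.
\end{proposition}

\begin{proof}
Let $H_c$ be the maximal compact connected normal subgroup of $H$. Its connected centre is trivial by Lemma~\ref{noabelian}, so $H_c$ is semisimple.

Suppose $H$ is not semisimple. The group $H/H_c$ has no nontrivial compact connected normal subgroup. So its nilradical is nontrivial and simply connected, and by Mostow's theorem~\cite{Mostow,Geng} every lattice of $H/H_c$ meets the nilradical in a lattice. Every lattice therefore also meets the centre of the nilradical in a lattice. The preimage of this centre in $H$ is a direct product $H_c\times Z_1$ of characteristic subgroups, with $Z_1$ a nontrivial vector group.

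The group $\Gamma_1:=\Gamma\cap(H_c\times Z_1)$ maps with finite kernel onto a lattice of $Z_1$, so it is virtually abelian. The identity component of the closure of its projection to $H_c$ is thus a torus $T$, and $T$ is normalised by $\Gamma$. Now $T\times Z_1$ contains a finite index subgroup of $\Gamma_1$ as a cocompact lattice. This contradicts Lemma~\ref{noabelian}.

Suppose next that $H$ is compact, so that $\Gamma\cap H$ is finite. Let $\lambda\in\Lambda\cap H$. For $\gamma\in\Gamma\cap\lambda\Gamma\lambda^{-1}$ we have $\lambda^{-1}\gamma\lambda\gamma^{-1}\in\Gamma\cap H$. So $\lambda$ is centralised by a finite index subgroup $\Gamma'$ of $\Gamma$. It induces an automorphism of $\Gamma'\backslash\widetilde Y$, which has finite order by Fact~\ref{gtfacts}. A power of $\lambda$ thus lies in the finite group $\Gamma\cap H$. So $\Lambda\cap H$ is a torsion linear group, and is virtually abelian by the Jordan--Schur theorem. It cannot then be dense in the nontrivial semisimple group $H$.
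\end{proof}

Let $H_0$ be the adjoint group of $H/H_c$, and let $\D$ be its symmetric space. Conjugation gives a continuous homomorphism $\rho:\overline\Lambda\to\aut(H_0)$ that maps $H$ onto $H_0=\aut(H_0)^\circ$. The group $\rho(\Gamma\cap H)$ is a lattice in $H_0$, and it is Zariski dense, see~\cite[Chapter~V]{Rag}. Its normaliser is therefore discrete. So $\Gamma_S:=\rho(\Gamma)$ is a lattice in $\aut(H_0)$. It is commensurated by $\Lambda_S:=\rho(\Lambda)$, which meets $H_0$ in a dense subgroup. By Margulis' theorem that an irreducible lattice with dense commensurator is arithmetic~\cite[Chapter~IX]{Margulis}, applied to each irreducible factor, $\Gamma_S$ is arithmetic.

We have
\begin{equation}
\label{core}
\bigcap_{h\in\Lambda_S\cap H_0}h\Gamma_Sh^{-1}=1.
\end{equation}
Indeed, this intersection is discrete and is normalised by a dense subgroup of $H_0$, so it is centralised by $H_0$. An arithmetic group has finitely many conjugacy classes of torsion elements. So by~\eqref{core}, after replacing $V$ by an open normal subgroup contained in finitely many suitable conjugates $\lambda V\lambda^{-1}$, we may assume that $\Gamma_S$ is torsion-free. This changes neither $\widetilde Y$ nor $\Lambda$.

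\medskip
\subsection{The map to the symmetric space}
We use the theorem of Jost--Zuo and T.~Mochizuki, see~\cite{TM1} and, for general groups, the appendix to~\cite{TM2}.

\begin{fact}
\label{harmonic}
Let $Y'$ be a smooth quasi-projective variety and let $\pi_1(Y')\to H_0$ have Zariski dense image. There is a unique equivariant pluriharmonic map $u$ from the universal cover of $Y'$ to $\D$ that is tame and pure imaginary. These two conditions at infinity are preserved by algebraic finite \'etale pullback. The $(1,0)$-part $\theta$ of $du$ is a holomorphic Higgs field. In particular its image at each point is an abelian subspace of $\mathfrak p_\CC$, where $\mathfrak p\subseteq\operatorname{Lie}(H_0)$ is the tangent space to $\D$ at the image point.
\end{fact}

Applying this to $(\Gamma\cap\rho^{-1}H_0)\backslash\widetilde Y$ gives a map $u:\widetilde Y\to\D$. For $\lambda\in\Lambda$, both $u$ and $\rho(\lambda)^{-1}\circ u\circ\lambda$ are tame pure imaginary equivariant maps for one finite index subgroup of $\Gamma$. So they are equal. By continuity $u$ is $\overline\Lambda$-equivariant. As $H$ is transitive on $\D$, the map $u$ is a surjective submersion. The next lemma is a form of Siu's rigidity, and its first step is the argument of Carlson and Toledo~\cite{CT}.

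\begin{lemma}
$\D$ has an $H_0$-invariant complex structure for which $u$ is holomorphic.
\end{lemma}

\begin{proof}
Let $\mathfrak a\subseteq\mathfrak p_\CC$ be the image of $\theta$ at a point $y$. Since $u$ is a submersion, $\mathfrak a+\overline{\mathfrak a}=\mathfrak p_\CC$. Since $\mathfrak a$ is abelian, $\mathfrak a\cap\overline{\mathfrak a}$ centralises $\mathfrak p$. But $\mathfrak p$ generates $\operatorname{Lie}(H_0)$, so $\mathfrak a\cap\overline{\mathfrak a}=0$. Thus $\theta$ has constant rank, and the complexification of $\ker du$ is $\ker\theta\oplus\overline{\ker\theta}$.

So the components of the fibres of $u$ are the leaves of a holomorphic foliation. Its transverse complex structure defines a complex structure $J_y$ on $T_{u(y)}\D$, which is locally constant in $y$ along each fibre. The stabiliser of $u(y)$ in $H$ is connected, because $\D$ is simply connected. It acts holomorphically and preserves each component of the fibre. Hence $J_y$ is invariant under the isotropy group of $u(y)$.

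Therefore $\D$ is Hermitian symmetric, and $J_y$ comes from one of its finitely many invariant complex structures. By connectedness of $\widetilde Y$, this structure does not depend on $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{shimura}]
Unimodularity was shown above. Since $u$ is an equivariant holomorphic submersion, $\Lambda_S$ acts holomorphically on $\D$. Also $H_0=\aut(\D)^\circ$, which gives~(i). So $S:=\Gamma_S\backslash\D$ is a Shimura variety. The map $u$ descends to a surjective holomorphic map $Y\to S$, which is algebraic by Borel's theorem~\cite{Borel}.

This morphism is defined over $k$. Indeed, $S$ has a finite \'etale cover $S'$ of general type~\cite{Mumford}, and the morphism lifts to $Y'\to S'$ with $Y'\to Y$ finite \'etale. Both covers are defined over $k$. By Fact~\ref{gtfacts}(b) the lift has finitely many conjugates under $\aut(\CC/k)$, so it is defined over the algebraically closed field $k$.

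We thus have a generic point $b\in S(M^V)\subseteq S(\Omega)$. For $\lambda\in\Lambda$, the point $\lambda b$ is given on $\widetilde Y$ by $y\mapsto u(\lambda^{-1}y)=\rho(\lambda)^{-1}u(y)$. So $(b,\lambda b)\in T_{\rho(\lambda)^{-1}}$. Since $\overline G=\Lambda V$ and $V$ fixes $b$, this proves~(ii) and~(iii).
\end{proof}

\bigskip
\section{Applications to differentially closed fields}
\label{sec:dcf}

\noindent
It remains to translate Theorem~\ref{shimura} into differential algebra. Suppose $p$ is not discrete, and let $S$ and $b$ be as in that theorem. Let $J_mS$ be the variety of $m$-jets of arcs in $S$. Since $S$ is defined over the constants, $b$ and its first $m$ derivatives give a point $\nabla_mb\in J_mS(\Omega)$. Let $Z_m$ be its Zariski locus over $k$, and let $\widetilde Z_m\subseteq J_m\D$ be the preimage of $Z_m(\CC)$. For $h$ in the commensurator of $\Gamma_S$, put
$$S_h:=(\Gamma_S\cap h^{-1}\Gamma_Sh)\backslash\D.$$
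The two finite \'etale maps $S_h\to S$ send $S_h$ birationally onto $T_h$. They induce finite \'etale maps $J_mS_h\to J_mS$.

\begin{lemma}
\label{invariant}
$\widetilde Z_m$ is invariant under $\aut(\D)^\circ$.
\end{lemma}

\begin{proof}
As $Z_m\to S$ is dominant, the fundamental group of the smooth locus of $Z_m$ has image of finite index in $\Gamma_S$. So $\widetilde Z_m$ has finitely many irreducible components, and $\Gamma_S$ permutes them transitively. Let $Q\leq\aut(\D)$ be the stabiliser of one component. It is closed and contains a finite index subgroup of $\Gamma_S$.

Let $h\in\Lambda_S$. Choose $g$ with $(b,gb)\in T_h$, and lift this pair to $b_h\in S_h(\Omega)$. Since $gb$ has the same type as $b$, the locus of $\nabla_mb_h$ maps onto $Z_m$ under both maps. Hence $h$ carries some component of $\widetilde Z_m$ to a component of $\widetilde Z_m$. That is, $h\in\Gamma_SQ\Gamma_S$.

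Now $\Gamma_SQ\Gamma_S$ is a finite union of closed sets $\gamma Q\gamma'$. By Theorem~\ref{shimura}(i) it contains $\aut(\D)^\circ$. So $Q$ has nonempty interior, and therefore contains $\aut(\D)^\circ$. This applies to every component.
\end{proof}

\medskip
\subsection{The dichotomy}

\begin{proof}[Proof of Theorem~\ref{main}]
If $p$ is discrete then case~(a) holds and the multiplicities are bounded, by Lemma~\ref{stabiliser}. Suppose $p$ is not discrete. By minimality $b$ is interalgebraic with $a$. We check that $q:=\tp(b/k)$ is automorphic. Condition~(2) of the definition is Theorem~\ref{shimura}(ii).

For condition~(1), let $h\in\aut(\D)^\circ$ commensurate $\Gamma_S$, and let $b'\in T_h(b)$. By Lemma~\ref{invariant} the two preimages of $Z_m$ in $J_mS_h$ coincide. So $\nabla_mb'\in Z_m$. It is a generic point of $Z_m$, since it is field-theoretically interalgebraic with $\nabla_mb$. As this holds for all $m$, quantifier elimination gives $b'\models q$.

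It remains to show that an automorphic type $\tp(b/k)$ of finite order has unbounded multiplicities. This will also show that the two cases are exclusive. A point of $T_h(b)$ has degree $[\Gamma_S:\Gamma_S\cap h^{-1}\Gamma_Sh]$ over $k(b)$. The commensurating $h$ in $\aut(\D)^\circ$ are dense, so the subgroups $\Gamma_S\cap h^{-1}\Gamma_Sh$ have trivial intersection, as in~\eqref{core}. Since $\Gamma_S$ is infinite and finitely generated, their indices are unbounded. In passing from $k(b)$ to $k\langle b\rangle$, degrees drop by at most a fixed factor, namely the degree over $k(b)$ of its algebraic closure in the finitely generated field $k\langle b\rangle$.

The geometric formulation is the case where $k$ is a field of constants and $p$ is the generic type of $(X,v)$. The self-correspondences of $(X,v)$ are then the loci of the pairs $(a,ga)$.
\end{proof}

\medskip
\subsection{Unimodularity}

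\begin{proof}[Proof of Theorem~\ref{unimodular}]
If $p$ is discrete then $G$ is unimodular, as it has a compact open normal subgroup. Otherwise it is unimodular by Theorem~\ref{shimura}. So $U$ and $gUg^{-1}$ have the same Haar measure, and $U\cap gUg^{-1}$ has the same index in both. By~\eqref{index} these indices are the degrees of $k\langle a,ga\rangle$ over $k\langle a\rangle$ and over $k\langle ga\rangle$.
\end{proof}

\medskip
\subsection{Equations of low order}

\begin{proof}[Proof of Theorem~\ref{orderthree}]
For large $m$ the order of $p$ is $\dim Z_m$. Embed $\D$ in its compact dual. By Lemma~\ref{invariant}, the complex analytic set $\widetilde Z_m$ is locally invariant under the complexification of $\aut(\D)^\circ$.

Since $b$ is not a constant point, a general jet in $\widetilde Z_m$ has nonzero velocity in some irreducible factor $\D_1$ of $\D$. If $\dim\D_1=1$ then the stabiliser of the base point moves the $2$-jet in a two-dimensional orbit. If $\dim\D_1\geq2$ then that stabiliser acts irreducibly on the tangent space of $\D_1$ and contains the scalars, so it moves the velocity in an orbit of dimension at least two. In either case $\dim Z_m\geq\dim\D+2$ for $m\geq2$.

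If the order is three, it follows that $\D$ is the upper half-plane, with coordinate $z$ say, and that the local $\operatorname{PSL}_2(\CC)$-orbits of general points are open in $\widetilde Z_3$. By the chain rule, the rational function $\chi:=\sch(y)+R\cdot(y')^2$ on $J_3S$ pulls back to the Schwarzian of $z$, which is $\operatorname{PSL}_2(\CC)$-invariant. So $\chi$ is constant on $Z_3$.

Finally, $R$ is defined over $\QQ^{\alg}$. Indeed, for $\sigma\in\aut(\CC/\QQ^{\alg})$ the rational quadratic differential $(R-R^\sigma)\,dy^2$ is invariant under all Hecke correspondences. Its pullback to $\D$ is then $\operatorname{PSL}_2(\RR)$-invariant, hence zero. So $c:=\chi(\nabla_3b)$ lies in $k$, and $b$ is a solution of order three of the equation $\chi=c$.
\end{proof}

\bigskip

\begin{thebibliography}{99}

\bibitem{BG} R.~Berman and H.~Guenancia. K\"ahler--Einstein metrics on stable varieties and log canonical pairs. {\em Geom. Funct. Anal.}, 24, 2014.

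\bibitem{Birkar} C.~Birkar. Singularities of linear systems and boundedness of Fano varieties. {\em Ann. of Math.}, 193, 2021.

\bibitem{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, and J.~Nagloo. A differential approach to Ax--Schanuel, I. Preprint, 2021.

\bibitem{Borel} A.~Borel. Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem. {\em J. Differential Geom.}, 6, 1972.

\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun, and T.~Peternell. The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension. {\em J. Algebraic Geom.}, 22, 2013.

\bibitem{CC} F.~Campana and B.~Claudon. Abelianity conjecture for special compact K\"ahler 3-folds. {\em Proc. Edinb. Math. Soc.}, 57, 2014.

\bibitem{Cano} J.~Cano. On the series defined by differential equations, with an extension of the Puiseux polygon construction to these equations. {\em Analysis}, 13, 1993.

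\bibitem{CT} J.~Carlson and D.~Toledo. Harmonic mappings of K\"ahler manifolds to locally symmetric spaces. {\em Publ. Math. IH\'ES}, 69, 1989.

\bibitem{CFN} G.~Casale, J.~Freitag, and J.~Nagloo. Ax--Lindemann--Weierstrass with derivatives and the genus 0 Fuchsian groups. {\em Ann. of Math.}, 192, 2020.

\bibitem{Faltings} G.~Faltings. Arithmetic varieties and rigidity. In {\em S\'eminaire de th\'eorie des nombres, Paris 1982--83}. Birkh\"auser, 1984.

\bibitem{FW} B.~Farb and S.~Weinberger. Isometries, rigidity and universal covers. {\em Ann. of Math.}, 168, 2008.

\bibitem{Fortuny} P.~Fortuny Ayuso. On the number of Puiseux exponents of an invariant branch of a vector field. arXiv:1709.09411.

\bibitem{Frankel} S.~Frankel. Locally symmetric and rigid factors for complex manifolds via harmonic maps. {\em Ann. of Math.}, 141, 1995.

\bibitem{FM} J.~Freitag and R.~Moosa. Finiteness theorems on hypersurfaces in partial differential-algebraic geometry. {\em Adv. Math.}, 314, 2017.

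\bibitem{FS} J.~Freitag and T.~Scanlon. Strong minimality and the $j$-function. {\em J. Eur. Math. Soc.}, 20, 2018.

\bibitem{Geng} A.~Geng. When are radicals of Lie groups lattice-hereditary? arXiv:1501.04216.

\bibitem{GKP} D.~Greb, S.~Kebekus, and T.~Peternell. \'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties. {\em Duke Math. J.}, 165, 2016.

\bibitem{GS} D.~Grigoriev and M.~Singer. Solving ordinary differential equations in terms of series with real exponents. {\em Trans. Amer. Math. Soc.}, 327, 1991.

\bibitem{HMX} C.~Hacon, J.~McKernan, and C.~Xu. On the birational automorphisms of varieties of general type. {\em Ann. of Math.}, 177, 2013.

\bibitem{HrSo} E.~Hrushovski and \v Z.~Sokolovi\'c. Strongly minimal sets in differentially closed fields. Unpublished manuscript, 1993.

\bibitem{JM} R.~Jaoui and R.~Moosa. Abelian reduction in differential-algebraic and bimeromorphic geometry. arXiv preprint, July 2022.

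\bibitem{Kawamata} Y.~Kawamata. Characterization of abelian varieties. {\em Compositio Math.}, 43, 1981.

\bibitem{KMM} S.~Keel, K.~Matsuki, and J.~McKernan. Log abundance theorem for threefolds. {\em Duke Math. J.}, 75, 1994.

\bibitem{KO} S.~Kobayashi and T.~Ochiai. Meromorphic mappings onto compact complex spaces of general type. {\em Invent. Math.}, 31, 1975.

\bibitem{Margulis} G.~Margulis. {\em Discrete subgroups of semisimple Lie groups}. Springer, 1991.

\bibitem{Marker} D.~Marker. Manin kernels. In {\em Connections between model theory and algebraic and analytic geometry}, Quad. Mat. 6, 2000.

\bibitem{SMochizuki} S.~Mochizuki. Correspondences on hyperbolic curves. {\em J. Pure Appl. Algebra}, 131, 1998.

\bibitem{TM1} T.~Mochizuki. A characterization of semisimple local system by tame pure imaginary pluri-harmonic metric. arXiv:math/0402122.

\bibitem{TM2} T.~Mochizuki. Kobayashi--Hitchin correspondence for tame harmonic bundles and an application. {\em Ast\'erisque}, 309, 2006.

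\bibitem{Mostow} G.~Mostow. Arithmetic subgroups of groups with radical. {\em Ann. of Math.}, 93, 1971.

\bibitem{Mumford} D.~Mumford. Hirzebruch's proportionality theorem in the noncompact case. {\em Invent. Math.}, 42, 1977.

\bibitem{Nadel} A.~Nadel. Semisimplicity of the group of biholomorphisms of the universal covering of a compact complex manifold with ample canonical bundle. {\em Ann. of Math.}, 132, 1990.

\bibitem{abelianity} OpenAI. The abelianity conjecture for special compact K\"ahler manifolds. Preprint, September 2026, github.com/openai/math.

\bibitem{abundance} OpenAI. Log abundance in characteristic zero. Preprint, September 2026, github.com/openai/math.

\bibitem{minmod} OpenAI. Minimal models and Mori fibre spaces for generalized log canonical $\QQ$-pairs. Preprint, September 2026, github.com/openai/math.

\bibitem{PS} J.~Pila and T.~Scanlon. Effective transcendental Zilber--Pink for variations of Hodge structures. arXiv:2105.05845.

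\bibitem{GST} A.~Pillay. {\em Geometric stability theory}. Oxford University Press, 1996.

\bibitem{PrSh} Y.~Prokhorov and C.~Shramov. Jordan property for Cremona groups. {\em Amer. J. Math.}, 138, 2016.

\bibitem{Rag} M.~Raghunathan. {\em Discrete subgroups of Lie groups}. Springer, 1972.

\end{thebibliography}

\end{document}
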